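\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=.9in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Es}{\mathsf{E}}
\newcommand{\Qs}{\mathsf{Q}}
\newcommand{\Fs}{\mathsf{F}}
\newcommand{\ef}{\mathfrak{e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

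\title[Newton's second law and measure-valued Euler flows]{The Supercritical Mean-Field Limits of Newton's Second Law and the Measure-Valued Solutions of the Incompressible Euler Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Classical solutions of the incompressible Euler equation on $\T^d$ are known to arise from $N$ identical particles with Coulomb repulsion of strength $N^{-\theta}$, for $1-\frac2d<\theta<1$. Rosenzweig, who obtained this range, asked whether weak solutions can be allowed. For the same system, in every dimension $d\geq2$ and on the whole range, we determine all limits with vanishing potential energy: they are exactly the measure-valued solutions of the Euler equation. In particular, every weak solution of bounded energy is a limit, whether or not it conserves energy. For $d\leq4$ and every $0<\theta<1$, we also show that at suitable diverging energies the limiting current can be any smooth incompressible field with constant mean. The proof steers the particles by a network of close binary collisions encoded in the initial data.
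\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
We are concerned with the passage from classical mechanics to the \emph{incompressible Euler equation}
\begin{equation}\label{eq:Eul}
\p_tu+\dv(u\otimes u)+\nabla p=0,\qquad \dv u=0
\end{equation}
on $\T^d=\R^d/\Z^d$, $d\geq2$. The microscopic model is \emph{Newton's second law} for $N$ identical particles,
\begin{equation}\label{eq:New}
\dot x_i=v_i,\qquad \dot v_i=-\frac1{\vep^2N}\sum_{j\neq i}\nabla\g(x_i-x_j),\qquad \vep^2N=N^\theta,
\end{equation}
where $\g$ is the mean-zero solution of $-\Delta\g=\delta_0-1$. For $\theta<1$, the limit $N\to\infty$ is called a \emph{supercritical mean-field limit}. Let $f_N=\frac1N\sum_i\delta_{(x_i,v_i)}$ be the empirical measure, with density $\rho_N$ and current $j_N$. The conserved energy is
\[
E_N=\frac1{2N}\sum_i|v_i|^2+U_N,\qquad U_N=\frac1{2\vep^2N^2}\sum_{i\neq j}\g(x_i-x_j).
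\]

Han-Kwan and Iacobelli \cite{HI} combined the modulated energies of Brenier \cite{Bre00} and of Duerinckx and Serfaty \cite{Ser}. For a solution $u\in L^\infty_tC^{1,s}_x$ of \eqref{eq:Eul} and well-prepared data, they proved that $f_N\rightharpoonup\delta_{u(t,x)}(dv)\,dx$ when $1-\frac2{d(d+1)}<\theta<1$. Rosenzweig \cite{Ros} enlarged the range to
\begin{equation}\label{eq:range}
1-\frac2d<\theta<1.
\end{equation}
Rosenzweig and Serfaty \cite{RS} treated Riesz interactions and confining potentials; see also the survey \cite{Ros26}.

These results rest on a Gronwall inequality with rate $\|\nabla u\|_{L^\infty}$. They give no information about rough flows, and \cite[Remark 1.3]{Ros} asks whether weak solutions can be allowed. Weak solutions are not determined by their initial data, even if they conserve energy \cite{DS10}. Thus a given one cannot in general attract all well-prepared data. The natural form of the question is to decide which flows are limits of \eqref{eq:New}.

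\subsection{Statement of main results}
We answer this question in terms of the solutions of DiPerna and Majda \cite{DM}.

\begin{mydef}
A \emph{measure-valued solution with energy $E$} on $[0,T]$ is a measurable family $f_{t,x}$ of probability measures on $\R^d$, with barycenter $u(t,x)$, satisfying the following. There are a distribution $p$ and a measurable family $R_t$ of measures on $\T^d$, with values in the nonnegative symmetric matrices, such that
\begin{gather*}
\dv u=0,\qquad \p_tu+\dv\Big(\int v\otimes v\,df_{t,x}+R_t\Big)+\nabla p=0,\\
\frac12\iint|v|^2\,df_{t,x}\,dx+\frac12\tr R_t(\T^d)=E\quad\text{for a.e. }t.
\end{gather*}
We always use the representative of $u$ that is weakly continuous in time.
\end{mydef}

Adding $c(t)I$ to $R_t$ shows that the energy identity may be replaced by the inequality $\leq E$.

\begin{thm}\label{thm:main}
Let $d\geq2$, let $\theta$ satisfy \eqref{eq:range}, and let $T>0$, $E\geq0$. For a measure $f$ on $[0,T]\times\T^d\times\R^d$, the following are equivalent.
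\begin{enumerate}[(i)]
\item There are solutions of \eqref{eq:New}, along a sequence $N\to\infty$, such that
\[
f_N\,dt\rightharpoonup f,\qquad E_N\to E,\qquad \int_0^T|U_N|\,dt\to0.
\]
\item $f=f_{t,x}(dv)\,dx\,dt$ is a measure-valued solution with energy $E$.
\end{enumerate}
The solutions in \textup{(i)} can be chosen so that $(\rho_N,j_N)\rightharpoonup(1,u)$ uniformly on $[0,T]$.
\end{thm}

The monokinetic limits of \cite{HI,Ros} are characterized as follows. Here $W_2$ is the quadratic Wasserstein distance.

\begin{cor}\label{cor:main}
Assume \eqref{eq:range} and let $u\in C([0,T];L^2(\T^d))$. There is a sequence of solutions of \eqref{eq:New} with $N\to\infty$ and
\begin{equation}\label{eq:cold}
\sup_{0\leq t\leq T}\Big(W_2\big(f_N(t),\delta_{u(t,x)}(dv)\,dx\big)+|U_N(t)|\Big)\to0
\end{equation}
if and only if $u$ is a weak solution of \eqref{eq:Eul} and $\|u(t)\|_{L^2}$ is constant.
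\end{cor}

The construction also reaches below the threshold in \eqref{eq:range}, if the energy exceeds the microscopic Coulomb energy $N^{1-\frac2d-\theta}$ by a power of $N$. No equation of motion survives there.

\begin{thm}\label{thm:hot}
Let $0<a<\frac1d$ and $1-\frac2d<\theta+2a<1$. Let $u$ be any smooth divergence-free field on $[0,T]\times\T^d$ whose mean is constant in time. There is a sequence of solutions of \eqref{eq:New} with $N\to\infty$ and $E_N=O(N^{2a})$ such that $(\rho_N,j_N)\to(1,u)$ in $\mathcal D'(\T^d)$, uniformly on $[0,T]$.
\end{thm}

Such an $a$ exists whenever $1-\frac4d<\theta<1$, hence for all $0<\theta<1$ if $d\leq4$.

\begin{remark}
Theorem \ref{thm:main} applies to every weak solution $u\in L^\infty_tL^2_x$. If $\|u(t)\|_{L^2}\leq\|u(0)\|_{L^2}$, we may take $E=\frac12\|u(0)\|_{L^2}^2$. The proof of Corollary \ref{cor:main} then shows that the data are well prepared, in the sense that the convergence in \eqref{eq:cold} holds at $t=0$. So anomalous dissipation and non-uniqueness both occur in limits of well-prepared Newtonian flows. The theorem also shows that limits need not solve any Vlasov-type equation: every homogeneous $f_t(dv)$ with constant momentum and energy occurs.
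\end{remark}

\begin{remark}
The initial data we construct are very special, and we make no claim about random data. We do not describe limits that retain potential energy, nor bounded-energy limits for $\theta\leq1-\frac2d$.
\end{remark}

Sz\'ekelyhidi and Wiedemann \cite{SW} showed that every measure-valued solution is generated by weak solutions of \eqref{eq:Eul}. Theorem \ref{thm:main} is a counterpart for a well-posed Hamiltonian system. See \cite{CVWY} for a related question about the low Mach number limit. On the particle side, the closest work we know is that of Dostoglou and Xue \cite{DX}, who obtained explicit non-unique compressible flows from designed collisions.

\subsection{Comments on the proof}
The implication (i)$\Rightarrow$(ii) is a compactness argument in the spirit of \cite{BG}, based on the commutator estimate of \cite{Ros}. The work is in the converse.

At the interparticle scale, the coupling constant in \eqref{eq:New} is $\vep^{-2}N^{-2/d}$, which tends to zero exactly when $\theta>1-\frac2d$. Particles then move almost freely, except when two of them nearly hit. Such an encounter acts as an elastic collision, and its outgoing direction can be set at will by a tiny change in the past. So it suffices to build a suitable network of point collisions. Shadowing of collision chains goes back to Poincar\'e's solutions of the second species; see \cite{BM,Bol}.

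There are three difficulties. First, each collision provides $d-1$ free parameters and imposes $d-1$ constraints. No continuous freedom remains to prescribe the directions or to avoid unwanted encounters. We recover it from discrete choices: we arrange the collisions in cycles containing a few very short flights, whose choice fixes the other directions digit by digit. The mechanism resembles the blenders of \cite{BD}.

Second, errors grow exponentially in microscopic time. We remove them every $20$ time units. Randomized collisions smooth the distribution, as the gain term of the Boltzmann equation does \cite{Lio}. Alternating transport and collisions, as in \cite{Bre84}, then returns it to the target.

Third, errors in the conserved quantities cannot be removed locally. We keep them in divergence form, with small potentials. This also keeps the long-range force small.

\subsection{Organization of article}
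Section \ref{sec:pre} states the main proposition and collects three lemmas. Section \ref{sec:dia} constructs the network of collisions, and Section \ref{sec:cou} turns it into a solution of \eqref{eq:New}. The main results are proved in Section \ref{sec:MR}.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
The \emph{moments} and \emph{fluxes} of a measure $F$ in $(x,v)$ are
\[
M[F]=\int\Big(1,v,\frac{|v|^2}2\Big)F(\cdot,dv),\qquad
J[F]=\int\Big(v\otimes v-\frac{|v|^2}dI,\frac{|v|^2v}2\Big)F(\cdot,dv).
\]
Let $\mu$ be a measure on a space with a position coordinate $x$. Its \emph{local mass} is $\|\mu\|=\sup_y|\mu|(\{|x-y|\leq1\})$. We write $\|\mu\|_w$ for the supremum of $\int\varphi\,d\mu$ over the $1$-Lipschitz functions with $|\varphi|\leq1$ that are supported in such a set. The symbol $N^{-c}$ stands for some negative power of $N$, and $N$ is always large.

\subsection{Profiles and microscopic units}
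A \emph{profile} is a pair of smooth functions $\bar f(t,x,v)\geq0$ and $p(t,x)$, $t\in\R$, bounded with all their derivatives, that have the following properties.
\begin{itemize}
\item For some $V\geq100$ and $c_0>0$, we have $\bar f=0$ for $|v|\geq0.95V$ and $\bar f\geq c_0$ on the \emph{core} $\{|v|\leq0.9V\}$.
\item $\int p\,dx=0$. For $t\leq1$, $p=0$ and $\bar f$ is independent of $(t,x)$.
\item $M[\bar f]=(1,u,\bar e)$ and $J[\bar f]=(\bar S,\bar q)$ satisfy
\begin{equation}\label{eq:prof}
\dv u=0,\qquad\p_tu+\dv\bar S+\tfrac2d\nabla\bar e+\nabla p=0,\qquad\p_t\bar e+\dv(\bar q+pu)=0.
\end{equation}
\end{itemize}

\begin{prop}\label{prop:main}
Assume \eqref{eq:range}. For every profile and every $\alpha>0$, there is an even integer $K$ with the following property. For all large integers $L$, there is a solution of \eqref{eq:New} on $[1,\infty)$ with $N=KL^d$ such that, as $L\to\infty$:
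\begin{enumerate}[(a)]
\item $E_N-\int\bar e\,dx\to0$ and $\sup_{t\geq1}\int_t^{t+1}|U_N|\to0$;
\item $\limsup|\iint\varphi\,d(f_N-\bar f)\,dt|\leq\alpha\|\varphi\|_{W^{1,\infty}}$ if $\varphi$ is supported in a unit time interval;
\item for $\varphi\in C^\infty(\T^d)$ and all $t\geq1$,
\[
\Big|\int\varphi\,d(\rho_N-1)\Big|+\Big|\int\varphi\,d(j_N-u)\Big|\leq C_\varphi\Big(\frac{\log^4N}L+\vep^2\|p\|_{C^2}\Big).
\]
\end{enumerate}
The integer $K$ and all bounds depend on the profile only through $V$, $c_0$ and the bounds on its derivatives.
\end{prop}

Until the end of Section \ref{sec:cou}, we dilate space and time by $L$ and give each particle mass $1/K$. Velocities are unchanged. The derivatives of order $k$ of the profile in $(t,x)$ become $O(L^{-k})$. The system lives on $\R^d/L\Z^d$ and reads
\begin{equation}\label{eq:micro}
\ddot X_i=-\lambda\sum_{j\neq i}\nabla G(X_i-X_j),\qquad-\Delta G=\delta_0-L^{-d},\qquad\lambda=\frac\kappa K,\quad\kappa=\frac1{\vep^2L^2}.
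\end{equation}
By \eqref{eq:range}, each of $\kappa$, $\vep$ and $L^{-1}$ is a constant times a negative power of $N$.

\subsection{Collisions}
The outgoing velocities of an elastic collision between $v$ and $w$, with \emph{direction} $\om\in S^{d-1}$, are
\[
v^\pm=\frac{v+w}2\pm\frac{|v-w|}2\om.
\]
The collision is \emph{straight} if $\{v^+,v^-\}=\{v,w\}$. Put $C_0=\|\bar f\|_{L^\infty}+1$. We fix a number $v_0\in(0,\frac18)$ that is small enough for Lemmas \ref{lem:pair}, \ref{lem:proj} and \ref{lem:close}.

\begin{lemma}\label{lem:pair}
Let $0\leq f(v)\leq C_0$ have mass in $[\frac12,2]$. There is a smooth symmetric function $k_f(v,w)\in[0,4]$, depending smoothly on $f$, with $\int k_f(v,w)f(w)\,dw=1$ for all $v$. It vanishes for $|v-w|\leq2v_0$ and is at least $\frac13$ for $|v-w|\geq3v_0$.
\end{lemma}
\begin{proof}
Let $k$ be a smooth radial cutoff, equal to $0$ on $B_{2v_0}$ and to $1$ outside $B_{3v_0}$. Set $k_f=k(v-w)(h(v)+h(w))$, where $h\,(k*f)+k*(hf)=1$. On $L^\infty$, the left side differs by $O(v_0^d)$ from the invertible operator $h\mapsto h\int f+\int hf$. So there is a unique solution, and it is close to $(2\int f)^{-1}$. The equation shows that it is smooth.
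\end{proof}

Thus $\Pi[f]=k_f\,f\otimes f$ is a symmetric coupling of $f$ with itself.

\begin{lemma}\label{lem:proj}
Let $0\leq f,f'\leq C_0$ be continuous and supported in $\bar B_V$, with the same moments and with mass in $[\frac34,\frac32]$. Suppose that $f\geq c_0/2$ on the core and that $\|f-f'\|_{L^\infty}$ is small. Then there are a symmetric coupling of $f$, bounded by $C1_{|v-w|\geq2v_0}f\otimes f$, and a random rule for choosing $\om$, such that $(v^+,v^-)$ has a bounded density with marginals $f'$. The collisions that are not straight have mass at most $C\|f-f'\|_{L^\infty}$.
\end{lemma}
\begin{proof}
For a signed density $q(v,w,\om)$, let $\p q=\int(\delta_{v^+}+\delta_{v^-}-\delta_v-\delta_w)\,dq$. For $|v|\leq V$, choose a smooth probability density $\gamma(v;w,\om)$, depending smoothly on $v$, on whose support $w$ and $v^\pm$ lie in the open core and differ from $v$. This is possible with $|w|<1$ and $\om$ nearly orthogonal to $v+w$. On that support the maps $(w,\om)\mapsto v^\pm$ are submersions. Hence $\p(h\gamma)=-h+\mathcal Kh$, where $\mathcal K$ has a smooth kernel and $\mathcal Kh$ is supported in the core. In particular, $-I+\mathcal K$ is Fredholm on $C(\bar B_V)$.

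Call $q$ \emph{interior} if it is smooth and supported where $v\neq w$ and all four velocities lie in the open core. Suppose that a measure $\phi$ annihilates the range of $-I+\mathcal K$, and $\p q$ for every interior $q$. Then $\phi=\mathcal K^*\phi$ is a smooth function, and it is a collision invariant on the core. Infinitesimal collisions give $a\cdot\nabla^2\phi\,b=0$ whenever $a\perp b$. So $\phi$ is a combination of $1,v,|v|^2$ on the core, and then everywhere because $\phi=\mathcal K^*\phi$.

It follows that $f'-f=\p q$ with $q=h\gamma+\sum_ia_iq_i$. Here the $q_i$ are finitely many fixed interior densities, and $(h,a_i)$ is a bounded linear function of $f'-f$. For small $v_0$, $q$ is supported in $|v-w|\geq2v_0$. Perform the collisions in the positive part of $q$ and the inverses of those in its negative part. Outside the core they consume $h_+=(f-f')_+\leq f$. In the core they consume at most $C\|f-f'\|_{L^\infty}\leq c_0/2$. Couple the rest of $f$ by $\Pi$, with straight collisions.
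\end{proof}

\subsection{The conservation laws}
We regard
\begin{equation}\label{eq:CL}
\p_t\rho+\dv j=0,\qquad\p_tj+\dv S+\tfrac2d\nabla e=0,\qquad\p_te+\dv q=0
\end{equation}
as a linear system for $M=(\rho,j,e)$ with \emph{input} $J=(S,q)$, where $S$ is symmetric and traceless. Let $\|M\|_*$ be the infimum of $\|(\Psi,\Phi,Y,Z,\Xi)\|_{C^5}$ over all representations
\[
\rho=\dv\dv\Psi+\Delta\dv Y,\qquad j=\dv\Phi+\nabla\dv Z,\qquad e=\dv\Xi
\]
with $\Psi,\Phi$ symmetric and traceless. Fix a radial $\chi\in C_c^\infty(B_1)$ with integral $1$ and vanishing second moments.

\begin{lemma}\label{lem:CL}
The following hold with constants independent of $L$.
\begin{enumerate}[(i)]
\item Every solution of \eqref{eq:CL} satisfies
\[
\|M(t)\|_*\leq C(1+|t-s|)^2\Big(\|M(s)\|_*+\sup_x\sum_{k\leq5}\Big|\int_s^t|\nabla^kJ|\Big|\Big).
\]
\item For every $M_0$ with $\|M_0\|_*<\infty$, there is a solution with $M(0)=M_0$, with $(M,J)=0$ for $t\geq1$, and with $\|(M,J)\|_{C^2_{t,x}}\leq C\|M_0\|_*$.
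\item $\|M-\chi*M\|_*\leq C\|M\|_{C^6}$.
\item For any matrix field $B$, both $(\dv\dv B,0,0)$ and $(0,\dv B,0)$ have norm at most $C\log L\,\|B\|_{C^6}$. If $M$ has mean zero, then $\|M\|_*\leq CL^3\|M\|_{C^6}$, and the factor $L^3$ can be dropped if $M$ has period $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The system is solved by letting the potentials evolve according to
\[
\dot\Psi=-\Phi,\quad\dot\Phi=-S,\qquad\dot Y=-Z,\quad\dot Z=-\tfrac2d\Xi,\quad\dot\Xi=-q.
\]
This gives (i). For (ii), solve with zero input, multiply $\Psi$ and $Y$ by a cutoff in time, and read off the other quantities.

By Taylor's formula, for each $k\leq3$, $\delta_0-\chi$ is a sum of derivatives of order $k$ of compactly supported measures. So the components of $M-\chi*M$ have the form $\p_{abc}H_{abc}$, $\p_{ab}H_{iab}$ and $\p_aH_a$, with each $H$ symmetric in the summed indices. The first is the double divergence of $\p_cH_{abc}$. The second is the divergence of $\p_b(H_{iab}+H_{aib}-H_{bia})$. Both tensors are symmetric and their traces are divergences, which gives (iii).

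For (iv), use the Fourier multiplier $\mathcal R$ of order $-1$ that inverts the divergence and takes symmetric traceless values (see \cite{DS13}). The multiplier $\mathcal R\dv$ is bounded on each dyadic block, and there are $O(\log L)$ blocks below frequency one.
\end{proof}

\section{Collision diagrams}\label{sec:dia}
In this section, particles move on straight lines and collide at points. Constants $C$ and $c$ depend only on the profile. Constants implicit in $O(\cdot)$ may depend on every parameter except $N$ and the small number $\eta$. We take $1/\eta$ to be an integer and set
\begin{equation}\label{eq:par}
D=3d+1,\quad K=2\eta^{-2D-2},\quad\delta=\eta^{1/3},\quad A=12D+21,\quad r_k=\delta^{1+4A(k+1)}.
\end{equation}

\subsection{Vertices, links and cycles}
A \emph{vertex} is a point $z=(t,x,v,w)$, up to the exchange of its incoming velocities $v,w$. The space of vertices has dimension $D$. A vertex is \emph{admissible} if $|v-w|\geq v_0$ and $|v|^2+|w|^2\leq2V^2$. All vertices that we create satisfy these inequalities with a fixed margin. Distances between vertices and segments refer to their positions in space-time.

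The \emph{ray} $\xi=(z,\om)$ is the half-line $\ell_\xi(s)=x+(s-t)v^+$, $s\geq t$. Its \emph{sibling} is $(z,-\om)$. The rays from $z$ form its \emph{cone}. Two rays $(z,\om)$ and $(z',\om')$, with velocities $a$ and $a'$, are \emph{linked} if they meet after both have started. The meeting defines a new vertex. The link is \emph{transversal} if
\begin{equation}\label{eq:trans}
(a-a')\cdot\om\neq0,\qquad(a-a')\cdot\om'\neq0.
\end{equation}
For fixed $z,z'$, the linearized meeting condition is
\begin{equation}\label{eq:lin}
\tfrac12(s-t)|v-w|\,d\om-\tfrac12(s-t')|v'-w'|\,d\om'+(a-a')\,ds=0.
\end{equation}
So near a transversal link, each direction is a local diffeomorphism of the other.

A \emph{chain} is a sequence $(z_i,\om_i)_{i=1}^n$ in which $(z_i,\om_i)$ is linked to $(z_{i+1},-\om_{i+1})$. Its \emph{first} and \emph{last} rays are $(z_1,-\om_1)$ and $(z_n,\om_n)$. It is a \emph{cycle} if these are linked too.

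A \emph{diagram} is built as follows. Start from $N/2$ \emph{open} vertices, with their incoming half-lines. Choose a cycle of open vertices, draw its $2n$ \emph{segments}, close its $n$ vertices and declare the $n$ new ones open. Repeat this finitely often. Continuing every open vertex straight, we obtain $N$ lines at each time. Let $F(t)$ be their distribution in $(x,v)$, with mass $1/K$ for each line.

A diagram is \emph{separated} if:
\begin{itemize}
\item distinct vertices are $r_0$ apart;
\item each vertex is at distance at least $r_1$ from the segments not incident to it;
\item segments without a common endpoint are $r_2$ apart.
\end{itemize}
In Section \ref{sec:cou}, the vertices of a diagram will be moved by $N^{-c}$ before it is extended. We therefore only assume half of these distances among existing objects, and we obtain the full distances for every pair involving a new one.

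A segment carries two lines, one outgoing from its first vertex and one incoming to its second. If we allow them to differ, their difference in position and velocity at the original middle time is the \emph{mismatch} of the segment. A cycle is \emph{stable} if its directions and new vertices can be continued as Lipschitz functions of its given vertices and of small prescribed mismatches. The Lipschitz constant and the size of the neighborhood may depend on $\eta$, but not on $N$ or on the cycle.

We shall often use the following observation.
\begin{itemize}
\item[(G)] Fix a point of space-time, and a second point or a line of bounded speed. Suppose that a line of bounded speed through the first point comes within $r$ of the second object, at a time at least $r'$ away from that of the first point. Then its velocity is within $Cr/r'$ of a fixed line in $\R^d$. For a velocity with bounded density, this has probability $O(r/r')$. For a ray from an admissible vertex, it confines $\om$ to two caps of radius $C\sqrt{r/r'}$.
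\end{itemize}
Indeed, $|s(v-w)-y|\leq Cr$ with $|s|\geq r'$ places $v$ near $w+\R y$.

\subsection{Closing chains}
The \emph{marked point} of a ray starting at time $t$ is its point at time $\max(t,1)+1$. When we measure distances, the first and last rays of a chain count as segments ending one time unit after their marked points. A chain, or a pair of chains, is \emph{$r$-regular} if each chain has at most $1/r$ vertices and the following are all at least $r$: the durations of the segments, the moduli in \eqref{eq:trans}, and the distances between non-adjacent segments.

A pair is \emph{closable} if its rays start in $[-20,20]$ with speed at most $1.1V$, and the marked point of the last ray of each chain is within $100V$ of that of the first ray of the other. Let
\[
\mathcal B=\{z:\tfrac15\leq t\leq\tfrac45,\ |v|\leq2,\ |w|\leq2,\ |v-w|\geq3v_0\}.
\]
Divide the space of vertices into cubes of side $\eta$. A set of open vertices is a \emph{reserve} if the cubes in $\mathcal B$ that it misses have local volume at most $\beta_0$.

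\begin{lemma}\label{lem:close}
There is $\beta_0=\beta_0(d,V)>0$ such that the following holds for every $r>0$ and all small $\eta$. Consider a separated diagram that has a reserve, segments of bounded length, and at most $K^2$ vertices in each unit ball of space-time. Any closable $r$-regular pair of chains of admissible open vertices can be completed to a stable cycle that keeps the diagram separated. The directions in the chains change by $O(\eta^2)$. At most $C$ reserve vertices are used, all within distance $C$ of the marked points, and the vertices created on their rays are admissible.
\end{lemma}

We call the vertices created on the rays of reserve vertices \emph{waste}.

\begin{proof}
We join the last ray $\ell^+$ of the first chain to the first ray $\ell^-$ of the second by a chain of reserve vertices, called a connector. A second connector is built independently at the other ends.

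\step{Step 1: a model connector.} Let $q_0$ and $q_n$ be the marked points of $\ell^+$ and $\ell^-$, with $n\geq3$ large enough. Choose points $p_1,\dots,p_n$ at time $\frac14$ and $q_1,\dots,q_{n-1}$ at time $2$. We require the velocities $a_i$, from $p_i$ to $q_{i-1}$, and $b_i$, from $p_i$ to $q_i$, to have norm less than $1$. Regard $p_i$ as a vertex with outgoing velocities $a_i,b_i$. Each transversality condition at $q_0,\dots,q_n$ says that a nonzero polynomial in the points does not vanish, so all of them hold for a generic choice. By compactness, $n$ and all margins depend only on $d$ and $V$. We take $4v_0$ smaller than all relative speeds that occur.

In the last side, insert $A$ more vertices with outgoing velocities $a_n,b_n$. We call them \emph{relays}. The $k$-th relay has time $s_k-\delta$, where $s_k=\frac14+\frac k{2A}$. Its ray of velocity $a_n$ meets its predecessor's ray of velocity $b_n$ at time $s_k$. The model now misses $\ell^-$ by $O(\delta)$.

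\step{Step 2: a random connector.} Choose the first direction $\om^1$ of the first chain uniformly in the cap of radius $\eta^2$ about its given value, and solve the links along the chain. Choose $\om^2$ likewise for the second chain.

We follow the model one vertex at a time, starting from $\ell=\ell^+$. Sample a meeting time $s$, a duration $h$ and velocities $a,b$, uniformly within $\gamma$ of their model values. Here $\gamma=\gamma(d,V)$ is small, and for a relay we sample $h/\delta$ in place of $h$. This defines a vertex at $(s-h,\ell(s)-ha)$ with outgoing velocities $a,b$. Give it a uniformly random incoming direction. If its $\eta$-cube contains no reserve vertex, we fail. Otherwise we take such a vertex, link it to $\ell$, and let its other ray be the new $\ell$. By \eqref{eq:lin}, this ray differs from the sampled one by $O(\eta/\delta)=O(\delta^2)$.

For the first $n$ vertices, transversality shows that the sampled vertex has a bounded density given the past. For a relay, rescaling shows that the conditional density is at most $C\delta^{-d}1_{|x-\ell(t)|\leq C\delta}$. Averaging over the previous sample of $b$ again gives a bounded density. These bounds depend only on $d$ and $V$. Hence, for small $\beta_0$, both connectors are completed with probability at least $\frac12$.

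\step{Step 3: closing the cycle.} Given a first direction of the second chain, turn the last relay by at most $C\gamma$ to link it to $\ell^-$. Then solve the links backward, through the connector and the first chain. Each relay has one flight of duration about $\delta$, linked to a flight of duration about $\frac1{2A}$. By \eqref{eq:lin}, the backward step across this link multiplies distances between directions by a factor comparable to $\delta$.

The resulting map is therefore defined on the cap of radius $2\eta^2$, has Lipschitz constant $O(\delta^A)$, and takes values within $O(\delta^A)$ of $\om^1$. Composing it with the map for the other connector gives a contraction. Its fixed point is a cycle whose first directions satisfy
\begin{equation}\label{eq:hat}
\hat\om^i=\om^i+O(\delta^A),\qquad i=1,2.
\end{equation}
The cycle is stable by the implicit function theorem.

\step{Step 4: separation within the cycle.} The two long segments next to a short one are nearly parallel and are offset by about $\delta(b_n-a_n)$. So they are $c\delta$ apart.

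For the other pairs, contract the short segments to points. Up to an error $o(1)$ as $\eta\to0$, each side of a connector is then drawn from a point of the previous side, with a velocity of bounded density given the past. The exception is the last side, which was turned in Step 3. We view it from its endpoint on $\ell^-$. The last relay has a bounded density given all sides but the preceding one, so by transversality the same is true of this velocity.

Apply (G) inductively along the connectors. The probability that two non-adjacent sides come within $r'$ tends to zero when $\eta\to0$ and then $r'\to0$. So, outside an event of probability $o(1)$, non-adjacent segments of the cycle are $c\delta$ apart. Adjacent ones have relative speed at least $v_0$.

\step{Step 5: separation from the diagram.} There are $O(K^2)$ existing vertices and segments near the cycle. Let $z$ be a vertex of the cycle. The vertices created on its rays are at least $\delta/2$ later than $z$. Existing vertices are $r_0/2$ away from $z$, and existing segments not incident to $z$ are $r_1/2$ away. Since $r_0/\delta=r_1/r_0=r_2/r_1=\delta^{4A}$, (G) shows that each existing object forbids $O(1)$ caps of radius $O(\delta^{2A})$ for the direction at $z$.

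If $z$ is in the $i$-th chain, its direction is a fixed bi-Lipschitz function of $\hat\om^i$. If $z$ is in the first connector, condition on $\om^1$ and on that connector. Its direction is then a function of $\hat\om^2$ whose inverse has Lipschitz constant $O(\delta^{-A})$, and $\om^2$ is still uniform. The second connector is symmetric. By \eqref{eq:hat}, each cap is hit with probability $O(\delta^A\eta^{-2})$. By \eqref{eq:par}, the total probability is $O(K^2\delta^A\eta^{-2})=O(\eta)$. So some outcome has all the required properties.
\end{proof}

\subsection{Rounds of collisions}
Give each vertex mass $2/K$. A set $P$ of vertices \emph{approximates} a measure $\mu$ with \emph{precision} $\epsilon$ and \emph{defect} $\zeta$ if, after removing local mass at most $\zeta$ from each, they have a coupling that moves all coordinates by at most $\epsilon$.

A \emph{round} on $\mu$ consists of two measures:
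\begin{itemize}
\item a measure $\Es$ on rays, even in $\om$, with vertex marginal $\mu$;
\item a symmetric measure $\Qs$ on linked pairs of rays, with marginal $\Qs_1\leq\Es$.
\end{itemize}
Its \emph{output} $\mu'$ is the distribution of the new vertex under $\Qs$, and its \emph{loss} is $\|\Es-\Qs_1\|$. In all our rounds the local masses are bounded, the vertices are admissible, the rays start in $[0,19]$ with speed at most $1.05V$, and the flight times are bounded above and below. We ignore rays after time $30$.

A round defines a Markov chain with killing. From a ray, pass to a partner according to the kernel $\Qs/\Es$, and then to the partner's sibling. A family of rounds is \emph{tame} if, for each $m$, the following two local masses tend to zero uniformly when $\eta\to0$ and then $r\to0$:
\begin{itemize}
\item that of the chains of length at most $m$, started from $\Es$, that are not $r$-regular;
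\item that of the pairs of rays, under $\Es\otimes\Es$, that come within $r$ of each other.
\end{itemize}

\begin{lemma}\label{lem:round}
For a tame family and $\zeta'>0$, there is $\zeta>0$ such that the following holds for small $\eta$. Let a set $P$ of open vertices approximate $\mu$ with precision $O(\eta^2)$ and defect $\zeta$. Then Lemma \ref{lem:close}, as long as its hypotheses on the diagram hold, yields cycles with these properties.
\begin{enumerate}[(i)]
\item The new vertices other than waste approximate $\mu'$ with precision $O(\eta^2)$ and defect $\zeta'$.
\item The unused part of $P$ has local mass at most $\zeta'$. The rays from the used part are within $O(\eta^2)$ of the support of $\Es$.
\item The waste and the used part of the reserve have local mass at most $C(\|\Es-\Qs_1\|+\zeta')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut each link with probability $m^{-1/2}$, and let $\mathsf T$ be the resulting kernel. Run the chain from $\Es-\Es\mathsf T$ until it is killed. This measure on chains visits rays according to $\sum_k(\Es-\Es\mathsf T)\mathsf T^k=\Es$, and links according to $(1-m^{-1/2})\Qs$. By symmetry it is invariant under reversal. Its end rays have local mass at most $C(\|\Es-\Qs_1\|+m^{-1/2})$. The visits made by chains longer than $m$ have local mass at most $C(1-m^{-1/2})^{m/2}$. Fix $m$ large and discard these chains.

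Classify the chains by the unit cubes $(Q,Q')$ containing their two marked points, and discard the classes of very small mass. The classes $(Q,Q')$ and $(Q',Q)$ have equal mass, and we pair them by the normalized product measure. The pairs are closable. By tameness, we lose arbitrarily little by keeping only the $r$-regular ones.

Next, weight each pair by the product, over its vertices, of the density with respect to $\mu$ of the part of $\mu$ that is coupled to $P$. This loses local mass at most $C_m\zeta$. Using the coupling, attach to each vertex a cube of side $\eta^2$ at distance $O(\eta^2)$. No cube is then used more than the mass of $P$ in it.

In each class, apply Carath\'eodory's theorem. It replaces the measure on pairs by $O(\eta^{-2D})$ atoms with the same total mass, the same use of each cube, and the same output in each cube of side $\eta^2$. Round the weights down to multiples of $2/K$. By \eqref{eq:par}, this loses $O(\eta^2)$.

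Finally, assign distinct vertices of $P$ to the resulting pairs. Solve the links of each chain, starting from its prescribed first direction. All data change by $O(\eta^2)$, so the pairs are $r/2$-regular. Close them one after another by Lemma \ref{lem:close}.
\end{proof}

A round has \emph{rate} $k$ if
\[
\Qs=k\,\delta_0\big(\ell_\xi(s)-\ell_{\xi'}(s)\big)\,\Es(d\xi)\,\Es(d\xi')\,\varpi(ds),
\]
where $\varpi$ is Lebesgue measure on an interval, a Dirac mass, or their sum. A measure on rays is \emph{ordinary} if it is bounded by $dx\,dv^+dv^-$ times a measure in $t$ of bounded mass. It is \emph{special} if $\om$ has a bounded density given the vertex, and space-time balls of radius $r$ have vertex mass at most $C(r+\eta)$.

\begin{lemma}\label{lem:tame}
Consider rounds with bounded rate in which $\Es$ is the sum of an ordinary and a special measure, both even, and no two special rays are linked. If all bounds are uniform, these rounds form a tame family.
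\end{lemma}
\begin{proof}
Under $\Es\otimes\Es$, the two vertices are $r''$ apart outside a small mass. By (G), the first ray then stays $r'$ away from the second vertex outside a small mass, if $r'\ll r''$. By (G) again, the same holds for the two rays with distance $r\ll r'$.

Now consider a chain. When it enters an ordinary vertex, the two outgoing velocities have a bounded density given the past. When it enters a special vertex, we integrate the Dirac mass against the velocity of the preceding ordinary ray. This shows that the special ray has law at most $C\Es$ given the earlier past.

By symmetry, we may run any part of the chain in either direction. Running it toward an ordinary ray shows that the quantities in \eqref{eq:trans} are rarely small. Two non-adjacent special rays have joint law at most $C\Es\otimes\Es$, so they are covered by the first paragraph. For any other non-adjacent pair, run the chain toward an ordinary member. That member is drawn from a point of the preceding segment. By induction, this point is away from the other member outside a small mass. Now apply (G).
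\end{proof}

\subsection{One stage of the construction}
Fix a smooth probability density $\psi$, supported in $[\frac1{10},\frac9{10}]$ and positive on $[\frac15,\frac45]$. Let
\[
\bar\mu=\psi(t)\,\Pi[\bar f(t,x,\cdot)]\,dt\,dx.
\]
A separated diagram is \emph{ready at time $0$} if:
\begin{enumerate}[(R1)]
\item its open vertices are admissible, have times in $(-20,1)$, and approximate $\bar\mu$ with precision $\eta^{3/2}$ and defect $\beta$;
\item $\|F(t)-\bar f(t)\|_w\leq\beta$ for $0\leq t\leq1$.
\end{enumerate}
Readiness at time $20n$ is defined by translation. Each stage below creates $O(K)$ vertices per unit ball, at times in $(0,21)$. So the bounds on lengths and numbers required in Lemma \ref{lem:close} persist from stage to stage, and we assume them from now on.

\begin{prop}\label{prop:stage}
For every small $\sigma>0$, there is $\beta\in(0,\sigma)$ such that the following holds for small $\eta$ and large $N$. Let a diagram be ready at time $0$. Let $M_-$ be within $N^{-c}$ of $\chi*M[F-\bar f](-20)$ in $C^8$. Suppose that the solution of \eqref{eq:CL} with value $M_-$ at time $-20$ and input $\chi*J[F-\bar f]$ has $\|M(0)\|_*\leq\beta$.

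Then a bounded number of generations of stable cycles extends the diagram to one, with distribution $F'$, such that:
\begin{enumerate}[(i)]
\item it is ready at time $20$, with $\beta$ and the precision halved;
\item $\|F'-F\|\leq C\beta$ on $[-20,0]$ and $\|F'-\bar f\|_w\leq C\sigma$ on $[0,21]$;
\item the solution of \eqref{eq:CL} with value $M_-$ at time $-20$ and input $\chi*J[F'-\bar f]$ has $\|M(20)\|_*\leq\beta/2$.
\end{enumerate}
\end{prop}
\begin{proof}
We choose $\sigma\gg\beta_1\gg\beta\gg\tau$, in this order, with $1/\tau$ an integer. We use at most $C/\tau$ rounds, each from a tame family. Their defects in Lemma \ref{lem:round} are chosen from the last round to the first, all smaller than $\tau^3$. Then we choose $\eta$. Vertices left unused by that lemma simply stay open.

\step{Step 1: two reserves.} In each $\eta$-cube, keep as many open vertices as possible without exceeding its $\bar\mu$-mass. By (R1), the discarded vertices and the shortfall have local mass at most $C\beta$. In each cube, set aside fractions $\sigma$ and $\tau$ of the kept vertices. The density of $\bar\mu$ is bounded below on $\mathcal B$. Hence these two sets are reserves, and remain so until local masses $c\sigma$ and $c\tau$, respectively, have been used. We use the first in Steps 1 and 2, and the second afterwards. The remaining kept vertices form a measure $\mu$ with
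\begin{equation}\label{eq:mu}
\|\mu-(1-\sigma)\bar\mu\|_w\leq C\beta.
\end{equation}

Make each discarded vertex a chain of length one with $\om\perp v+w$, so that both speeds are at most $V$. Pair it with a nearby reserve vertex, chosen away from its rays and given a direction that makes the pair regular, using (G). Close the pair by Lemma \ref{lem:close}. Now all open vertices have positive times, and the first claim in (ii) holds.

\step{Step 2: smoothing.} We perform four rounds. In each, $\om$ has a smooth rotation-invariant law within a small angle $\vartheta\leq\sigma$ of the straight directions. For $i=1,2,3$, the rate is
\[
\frac{1-\beta_1}{1-\sigma}\,\psi(s-2i)\,k_{\bar f(s,x,\cdot)}(a,a')\,\Theta.
\]
Here $x$ is the meeting point, $a,a'$ are the velocities, and $\Theta$ is a smooth cutoff to uniformly transversal links. Because of $\Theta$, the Dirac mass can be integrated out in $(s,\om')$. So the probability that a given ray is linked, and the integral of a smooth function against the output, are multilinear forms in $\mu$ with smooth kernels of bounded support.

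Suppose first that $\mu=(1-\sigma)\bar\mu$, $\vartheta=0$, $\Theta=1$ and that $\bar f$ is constant in $(t,x)$. Then round $i$ links each ray with probability $(1-\beta_1)^{2^{i-1}}$, and its output is a multiple of a time translate of $\bar\mu$. Now take $\vartheta$ small and $\Theta$ close to $1$, and then $\beta$ small and $L$ large. By \eqref{eq:mu}, the actual probabilities lie in $[1-C\beta_1,1]$. So these are rounds, with loss at most $C\beta_1$. All speeds stay below $0.96V$.

A ray of the fourth round descends from a tree with eight leaves drawn from $\mu$. We claim that for almost every tree built on $\bar\mu$, the line of this ray is a submersive function of the free directions in the tree, the leaves being fixed. We check this one generation at a time, using Fubini's theorem. Write $U=(v+w)/2$ and $g=|v-w|/2$.
\begin{itemize}
\item A first-generation vertex can be moved along the intersection of two cones, with $(\dot t,\dot x)\neq0$. At time $s$, its own cone then has normal velocity
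\[
\om\cdot(\dot x-\dot tU)-\dot tg+(s-t)(\om\cdot\dot U+\dot g).
\]
This is nonzero for almost every $(\om,s)$. So the position of its ray at time $s$ is submersive.
\item Hence a second-generation vertex can be moved freely in $x$ at fixed $t$. Its rays then form an immersed family of lines of dimension $2d-1$. The map $x\mapsto x+(s-t)v^+$ is a local diffeomorphism for all but $d$ values of $s$. So the position at time $s$ is submersive, and the velocity can be varied with this position fixed.
\item Hence a third-generation vertex can be moved freely in $x$, and at a fixed point we can arrange $\dot v\neq0$ and $\dot w=0$. Then $\om\cdot\dot v^+=\frac12\dot v\cdot(\om+\frac{v-w}{|v-w|})$, which is nonzero for almost every $\om$. Varying $\om$ gives the other components of $v^+$.
\end{itemize}

Select rays of the fourth round by a smooth cutoff supported in the set of submersive trees. This set is invariant under translations in $x$ and Galilean boosts, which act transitively on lines. So the cutoff can be chosen to remove at most $\beta_1$ from the density of lines built on $\bar\mu$, uniformly in $(x,v)$. We fix it before $\beta$. The density $f$ of the selected lines is the integral of a smooth kernel against $\mu^{\otimes8}$. By \eqref{eq:mu},
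\begin{equation}\label{eq:smooth}
\|\nabla_x^k(f-\bar f)\|_{L^\infty}\leq C\sigma,\qquad k\leq6.
\end{equation}
The fourth round links the selected rays at time $8$ with rate $k_f$. Its loss is at most $C\beta_1$ and its output is $\Pi[f]$. The first reserve suffices, since $\beta,\beta_1\ll\sigma$.

These four rounds are tame. Indeed, replace $k_f$ by its upper bound. Thanks to the cutoffs, the measures on chains and on pairs of rays are then weakly continuous functions of $\mu$. Since $\mu\leq\bar\mu$ on each $\eta$-cube, every weak limit of translates of $\mu$ as $\eta\to0$ has bounded density. For such a limit all rays are ordinary, and the proof of Lemma \ref{lem:tame} applies.

\step{Step 3: absorbing the waste.} Let $\nu$ consist of the waste made so far and the rest of the first reserve. Then $\|\nu\|\leq C\sigma$, and its times are at most $9$. Each vertex of $\nu$ lies on the cone of a kept vertex, with at most two on each cone. The vertices whose cone meets a given ball of radius $r$ have $\bar\mu$-mass at most $Cr$. Hence $\nu$ gives mass at most $C(r+\eta)$ to such a ball.

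For a vertex of $\nu$, take $\om\perp v+w$. For each outgoing velocity $a$, take $b$ with
\[
|b|<1,\qquad|a-b|>\tfrac12,\qquad(a-b)\cdot\om\neq0.
\]
For the collision of $a$ and $b$, take a direction $\om'$, nearly orthogonal to $a+b$, whose outgoing velocities $a'$ satisfy $|a'|<0.8V$ and $(a'-a)\cdot\om\neq0$. These conditions are open. By compactness, we can sort the vertices into finitely many classes and draw $\om,b,\om'$ from smooth densities depending only on the class, so that the conditions hold uniformly and $|a|\leq1.01V$.

In the fifth round, the vertices $\Pi[f]$ continue straight. Each ray from $\nu$ is linked, at a time $s$ with law $\psi(s-10)$, to one of their rays having velocity $b$. Since $(a-b)\cdot\om\neq0$, the partner's line is a submersive function of $(\om,s,b)$. So the partners have a smooth density, supported in the core and of size $C\sigma$ in $C^6$. They are therefore available, and the rate is bounded. Link the remaining straight rays at time $11$ using Lemma \ref{lem:pair}.

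In the sixth round, the vertices made on the rays from $\nu$ take the direction $\om'$, and the others continue straight. The new line is a submersive function of $(\om,s,b,\om')$: the last two variables move $a'$ freely, and the first two move the vertex along a cone transversal to the line. So these lines also have a smooth density of size $C\sigma$ in $C^6$. Link them to slow straight rays as before, at a time with law $\psi(s-12)$. Link the remaining rays at time $13$.

Both rounds have no loss and are tame by Lemma \ref{lem:tame}. Let all their final vertices continue straight. The resulting rays are ordinary. Their density, again called $f$, satisfies \eqref{eq:smooth} at time $14$.

\step{Step 4: planning the return to $\bar f$.} Let $F_1$ be the distribution of the present diagram. Let $M$ solve \eqref{eq:CL} with value $M_-$ at time $-20$ and input $\chi*J[F_1-\bar f]$. Outside a local mass $C\sigma$, every line has been deflected by at most $C\sigma$. So (R2) and Lemma \ref{lem:CL}(i) give
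\[
\|F_1-\bar f\|_w\leq C\sigma\ \text{ on }[0,14],\qquad\|M(14)\|_*\leq C\sigma.
\]
Both $F_1$ and $\bar f$ satisfy \eqref{eq:CL} up to errors $N^{-c}$, so $M$ stays within $N^{-c}$ of $\chi*M[F_1-\bar f]$ in $C^6$. Also $\|F_1(14)-f(14)\|_w\leq C\tau$. Therefore
\[
M(14)=\chi*M_f+M_1,\qquad M_f=M[f-\bar f](14),\qquad\|M_1\|_{C^6}\leq C\tau.
\]
By Lemma \ref{lem:CL}(iii), $M_f+M_1=M(14)+M_f-\chi*M_f$ has norm at most $C\sigma$. Let $(M^*,J^*)$ be the solution in Lemma \ref{lem:CL}(ii) that starts from this value at time $14$.

Interpolate smoothly in time between $f(14)$ and $\bar f$ during $[14,15]$. Then add a fixed bump, supported in the core, times a cubic polynomial in $v$. We choose the coefficients so that the result $f^*$ satisfies
\[
M[f^*-\bar f]=M^*,\qquad J[f^*-\bar f]=J^*.
\]
Then $f^*\geq0$, $f^*-\bar f$ has size $C\sigma$ in $C^2_{t,x}$, and $f^*=\bar f$ for $t\geq15$. Moreover, $f^*$ satisfies \eqref{eq:CL} up to $C/L$.

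\step{Step 5: following the plan.} At each time $t_i=14+i\tau\leq19$, we link all rays by the coupling of Lemma \ref{lem:proj}. Its rule for $\om$ is used in the next round. The outgoing density is to be
\[
f^*(t_i,x,v)+\sum_{k\leq i}h_k\big(x-(t_i-t_k)v,v\big),
\]
where $h_i$ is supported in the core and is chosen to match the incoming moments. We have $|h_0|\leq C\tau$ by the bound on $M_1$. For $i\geq1$, Taylor's formula and the conservation laws give $|h_i|\leq C\tau^2$. The incoming and outgoing densities differ by at most $C\sigma$ for $i=0$ and $C\tau$ for $i\geq1$, so the lemma applies.

The last round has rate $\psi(s-20)k_f$, where $f$ now denotes the density of the rays emitted at time $19$. All these rounds are ordinary and have bounded rate and no loss. So Steps 3 and 5 use at most $C\tau^2$ of the second reserve.

The last output is within $C\tau$ of $\psi(t-20)\Pi[\bar f]$ in local mass. The other open vertices have local mass at most $C\tau$ and times in $(0,21)$. Furthermore,
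\[
\|F'-F_1\|_w\leq C\tau\ \text{ before time }14-\tau,\qquad\|F'-f^*\|_w\leq C\tau\ \text{ on }[14+\tau,21],
\]
and $\|F'-\bar f\|_w\leq C\sigma$ in between. This proves (i) and (ii).

For (iii), note that $M(14)-\chi*M^*(14)=M_1-\chi*M_1$, which has norm at most $C\tau$. Comparing with the solution $\chi*M^*$ by Lemma \ref{lem:CL}(i) gives a norm at most $C\tau\leq\beta/2$ at time $20$.
\end{proof}

\section{From diagrams to Coulomb trajectories}\label{sec:cou}
All parameters of Section \ref{sec:dia} are now fixed, and constants may depend on them. Write $G=G^s+G^r$. Here $G^s$ is the Euclidean Coulomb potential times a radial cutoff, equal to $1$ near the origin and supported in $|x|\leq r_2^2$. The function $G^r$ is smooth.

\subsection{A single encounter}
Consider two particles subject to given forces $\Fs=(\Fs_1,\Fs_2)$:
\begin{equation}\label{eq:two}
\ddot X_1=-\lambda\nabla G^s(X_1-X_2)+\Fs_1(t),\qquad\ddot X_2=\lambda\nabla G^s(X_1-X_2)+\Fs_2(t).
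\end{equation}

\begin{lemma}\label{lem:two}
Let $z$ be an admissible vertex at time $t_0$, with direction $\om$. Assign the outgoing velocities to the two particles so that their relative velocity turns by at least $\pi/4$. Let $X^0$ be the pair of broken lines, and suppose that $\ef=\lambda^{1/(2d)}+\|\Fs\|_{W^{1,\infty}}$ is small. Then \eqref{eq:two} has a solution $X$ on $|t-t_0|\leq100$, with bounded speeds, such that:
\begin{enumerate}[(i)]
\item $|X-X^0|\leq C\ef$, and $|\dot X-\dot X^0|\leq C\ef$ for $|t-t_0|\geq\lambda^{1/(2d)}$;
\item $X$ is a $C$-Lipschitz function of $(z,\om,\Fs)$ in the uniform norm;
\item for $|t-t_0|\geq r_2$, the pair $(X-X^0,\dot X-\dot X^0)$ has Lipschitz constant $C\ef$ in $(z,\om)$ and $C$ in $\Fs$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $t_0=0$, and give the center of mass the same Cauchy data as for $X^0$. The relative position $y$ solves $\ddot y=\lambda'y/|y|^d+b(t,y)$, where $\lambda'$ is a constant multiple of $\lambda$ and $\|b\|_{W^{1,\infty}}\leq C\ef$.

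First let $b=0$. Let $Y$ solve $\ddot Y=Y/|Y|^d$ with $Y(0)=e\in S^{d-1}$ and $\dot Y(0)=h\perp e$. Put $W(r)=\int_1^rs^{1-d}ds$. The angle between $e$ and the outgoing asymptote is
\[
\Omega(|h|)=\int_1^\infty\frac{|h|\,dr}{r^2\sqrt{2W(r)+|h|^2(1-r^{-2})}}.
\]
Differentiating under the integral shows that the odd extension of $\Omega$ is a diffeomorphism from $\R$ to $(-\frac\pi2,\frac\pi2)$. So $(e,h)$ is a smooth function of the two asymptotic directions of motion, as long as these differ. Choose them as prescribed by $X^0$, and put $y_0(t)=r_*Y(t/t_*)$ with $t_*^2=r_*^d/\lambda'$. We fix $r_*$ by requiring speed $|v-w|$ at distance one:
\[
\lambda'r_*^{2-d}\big(|h|^2+2W(1/r_*)\big)=|v-w|^2.
\]

Let $\p$ denote a derivative in $(v,w,\om)$. If $d\geq3$, then $r_*$ and $t_*$ are comparable to $\lambda^{1/(d-2)}$. The velocity and its derivative $\p$ differ from the prescribed ones by $O(r_*/|t|)$. If $d=2$, then $r_*\leq e^{-c/\lambda}$. For $|t|\geq\lambda^2$, the motion is radial up to exponentially small terms, with $|\dot y_0|^2=|v-w|^2+2\lambda'\log|y_0|$. Integration gives (i)--(iii) for $y_0$ in both cases. The same formulas give, with $a=\lambda'|y_0|^{-d}$,
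\begin{equation}\label{eq:y0}
t^2a\leq\frac C{\log(2|y_0|/r_*)},\qquad|\p y_0|\leq C|t|^{-1/2}|y_0|,\qquad t^2\leq C|y_0|.
\end{equation}
The factor $|t|^{-1/2}$ is needed only for $d=2$. There $\p\log r_*=O(1/\lambda)$, and this multiplies $y_0-t\dot y_0=O(|y_0|/\log(2|y_0|/r_*))$. The logarithm is at least $c/\lambda$ for $|t|\geq\lambda^2$.

For general $b$, let $y=y_0+y_1$, where $y_1$ has zero Cauchy data at $t=0$. Suppose that a function $y_2$ with zero Cauchy data satisfies $|\ddot y_2|\leq C(a+\ef)|y_2|+B|t|^{-k}$, with $k\in\{0,\frac12\}$. Then
\[
|y_2|+|t\dot y_2|\leq CB|t|^{2-k}.
\]
This follows from Gronwall's inequality for $|t|\leq C't_*$, with $C'$ large. For larger $|t|$ it follows by absorption, since $t^2a$ is small there.

With $k=0$ and a continuity argument, we get $|y_1|+|t\dot y_1|\leq C\ef t^2$, so that $|y_1|\leq|y_0|/2$. We also get the Lipschitz dependence on $\Fs$, and hence on $t_0$, which only translates $\Fs$. By \eqref{eq:y0}, the equation for $\p y_1$ has a source bounded by $C\ef+Ca|y_1||\p y_0|/|y_0|\leq C\ef|t|^{-1/2}$. The case $k=\frac12$ completes the proof.
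\end{proof}

\subsection{Shadowing}
Consider a diagram obtained after $n$ stages, on the time interval $[-20,20n+40]$. At every vertex, label the outgoing lines so that the relative velocity turns by at least $\pi/2$. A straight vertex thus becomes a head-on collision. This identifies $N$ particles.

Our unknowns are the mismatches $m$ of all segments and forces $\Fs_i(t)$ on all particles. For each initial vertex, we include in $m$ a displacement of its position and of its mean velocity. By stability, $m$ determines all vertices and directions, with open vertices kept straight. Lemma \ref{lem:two} gives two curves along each segment, one from each end. Glue them by a partition of unity near the middle time to obtain paths $X_i$. Define
\[
\Fs_i'=-\lambda\sum_{j\neq i}\nabla G^r(X_i-X_j).
\]
Let $m'$ be the mismatch that cancels the difference between the two corrections $(X-X^0,\dot X-\dot X^0)$ at the middle time. For an initial vertex, let $m'$ cancel the correction to the position and velocity of the center of mass at time $-20$.

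A \emph{realization} is a fixed point of $(m,\Fs)\mapsto(m',\Fs')$. Its paths solve Newton's equations in which $G^r$ acts between all pairs and $G^s$ acts only between the two particles at a vertex. It conserves energy and momentum.

\begin{lemma}\label{lem:shadow}
Suppose that $(m^n,\Fs^n)$ is a realization after $n$ stages, with $m^n$, $\Fs^n$ and the displacements of all vertices of size $N^{-c}$. Extend its diagram by Proposition \ref{prop:stage}, and put
\[
\ef_n=\lambda^{1/(2d)}+\max_i|\Fs_i^n(20n)|.
\]
Then the extended diagram has a realization. At time $t$, the mismatches, forces and vertices change by at most $C\ef_n2^{t-20n}$. So do the paths, for $t\leq20(n-1)$. The constant is independent of $n$.
\end{lemma}
\begin{proof}
Extend $m^n$ by zero and $\Fs^n$ by constants. Use uniform norms with weight $\Lambda^{20n-t}$. Each stage has a bounded number of generations and involves a bounded range of times. So, for a large fixed $\Lambda\geq2$, the vertices and directions are $C$-Lipschitz functions of $m$, uniformly in $n$.

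The number of particles per unit ball is bounded, and $|\nabla^2G^r(x)|\leq C(1+|x|)^{-d}$. Hence $X\mapsto\Fs'$ has Lipschitz constant $C\lambda\log L$, and $|\dot\Fs'|\leq C\lambda\log L$. We work with forces that satisfy this last bound. By Lemma \ref{lem:two}, $m'$ has Lipschitz constant $o(1)$ in $m$ and $C$ in $\Fs$. The map is therefore a contraction for the norm $\|m\|+C'\|\Fs\|$, if $C'$ is large.

At $(m^n,\Fs^n)$, the residual vanishes before time $20(n-4)$. After that time, the paths are within a bounded distance of their old positions at time $20n$. So the residual is at most $C\ef_n$, and the contraction principle applies.
\end{proof}

\subsection{The long-range field}
For a realization, let $(\rho,j,e)$ be the moments of $\frac1K\sum_i\delta_{(X_i,\dot X_i)}$, and let $F$ be the distribution of its diagram. Write each pair potential as $\chi*\chi*G+H_{ij}$. By the mean value property, $H_{ij}$ is radial and supported in $B_2$. Let
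\[
h=\frac\lambda{2K}\sum_{i\neq j}H_{ij}(X_i-X_j)\,\delta_{X_i},\qquad\phi=\kappa\,G*\chi*\rho=p+\phi'.
\]
The long-range force is $-\chi*\nabla\phi$. We measure the error by $\tilde M=(\tilde\rho,\tilde\jmath,\tilde e)$, where
\[
\tilde\rho=\chi*\rho-1+\kappa^{-1}\Delta p,\qquad\tilde\jmath=\chi*j-\bar\jmath,\qquad\bar\jmath=u+\kappa^{-1}\nabla\p_tp.
\]
The terms in $p$ are $O(\vep^2)$, and the one in $\tilde\rho$ is the corrector of \cite{HI}. Note that $-\Delta\phi'=\kappa\tilde\rho$. To define $\tilde e$, let
\[
\mathcal E=\chi*\Big(e+h+\frac{|\nabla\phi'|^2}{2\kappa}\Big)-\bar e.
\]
Then $\tilde e$ is $\mathcal E(t)-\mathcal E(-20)+e_0$ minus its spatial mean. Here $e_0$ is the last component of $\chi*M[F-\bar f](-20)$ for the unperturbed initial diagram, which is periodic and is chosen below.

\begin{lemma}\label{lem:field}
Suppose that $\|\tilde M\|_*\leq\log^{10}N$ at time $-20$ and on an interval $I$ of length at most $\log^2N$. Then, on $I$:
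\begin{enumerate}[(i)]
\item $|\Fs_i|+\kappa^{-1}|\nabla\phi|^2\leq N^{-c}$;
\item $\tilde M$ is within $N^{-c}$ of $\chi*M[F-\bar f]$ in $C^8$;
\item $\tilde M$ is within $N^{-c}$, in the norm $\|\cdot\|_*$, of any solution of \eqref{eq:CL} with input $\chi*J[F-\bar f]$ that agrees with it at one time in $I$.
\end{enumerate}
The exponent in \textup{(i)} depends only on $d$ and $\theta$.
\end{lemma}
\begin{proof}
The functions $\tilde\rho$ and $\tilde\jmath$ are bounded in every $C^k$. The representation of $\tilde\rho$ and the multiplier bound used in Lemma \ref{lem:CL} give $\|\phi'\|_{C^k}\leq C_k\kappa\log^{11}N$. Since $|\nabla p|\leq C/L$ and $\kappa^{-1}L^{-2}=\vep^2$, this proves (i).

The mean of $e+h+|\nabla\phi|^2/2\kappa$ is conserved, and so is that of $\bar e$. Hence $\tilde e=\chi*(e+h)-\bar e+O(N^{-c})$. Throughout an encounter, the momentum of the pair and its energy, including $\lambda G^s$, stay within $N^{-c}$ of those of the vertex. Together with Lemma \ref{lem:two}(i), this gives (ii).

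For (iii), call a field \emph{small} if each of its spatial derivatives, integrated in absolute value over any unit time interval, is $O(N^{-c})$ uniformly in $x$. The proof of Lemma \ref{lem:two} gives
\begin{equation}\label{eq:short}
\lambda\int_t^{t+1}\big(|H_{ij}|+|X_i-X_j||\nabla H_{ij}|\big)\leq N^{-c}.
\end{equation}
The measure $\delta_{X_i}-\delta_{X_j}$ is the divergence of a measure of mass $|X_i-X_j|$ on the segment between the two points. So, after convolution with $\chi$, the short-range forces add only divergences of small fields to the equations for $j$ and $e+h$. Also, $\chi*h$ is small, and the mollified fluxes differ from $\chi*J[F]$ by small fields.

For the long-range force, $\rho\,(\chi*\nabla\phi)-(\chi*\rho)\nabla\phi$ is the divergence of a measure of local mass $C\|\nabla\phi\|_{L^\infty}$. The same holds with $j$ in place of $\rho$. In the momentum equation we use
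\[
(\chi*\rho)\nabla\phi=\nabla p+\nabla\phi'-\kappa^{-1}\dv\big(\nabla\phi\otimes\nabla\phi-\tfrac12|\nabla\phi|^2I\big).
\]
The first term cancels the pressure in \eqref{eq:prof}. The others are divergences of small fields.

In the energy equation we use $\p_t\tilde\rho+\dv\tilde\jmath=0$ to write
\begin{align*}
(\chi*j)\cdot\nabla\phi={}&\dv(pu)+\p_t\frac{|\nabla\phi'|^2}{2\kappa}+\dv\big(\phi'(\chi*j-\kappa^{-1}\nabla\p_t\phi')\big)\\
&+(\bar\jmath-u)\cdot\nabla p-\phi'\dv\bar\jmath+\tilde\jmath\cdot\nabla p.
\end{align*}
The third term is the divergence of a small field, because $\kappa^{-1}\nabla\p_t\phi'=\nabla\Delta^{-1}\dv\tilde\jmath=O(\log L)$. In the last term, write $\tilde\jmath=\dv(\Phi+I\dv Z)$ and move the derivative onto $\nabla p$. The second line then becomes the divergence of a field of size $N^{-c}$, plus a source of size $N^{-c}/L$. Such a source, minus its mean, is also the divergence of a field of size $N^{-c}$.

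After convolution with $\chi$, we find that $\tilde M$ solves \eqref{eq:CL} with input $\chi*J[F-\bar f]$, up to divergences of small fields in the last two equations. Lemma \ref{lem:CL}(i) and (iv) give (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Take $\sigma\ll\alpha$ in Proposition \ref{prop:stage}.

\step{Initial diagram.} The profile is initially homogeneous, and we use a configuration of period $1$ with $K/2$ vertices per cell. Put $\lfloor K\bar\mu(Q)/2\rfloor$ of them in each cube $Q$ of side $\eta^2$, and the remaining fraction $O(\eta^2)$ anywhere in the support of $\bar\mu$. Move their times by $O(\eta^2)$ so that they are $\eta^2/K$ apart within a cell. Apply an affine change of velocities, of size $O(\eta^2)$, so that the momentum and energy are exactly those of $\bar f$.

This diagram is ready at time $0$. By Lemma \ref{lem:CL}(iv), $\|\chi*M[F-\bar f]\|_*=O(\eta^2)$ on $[-20,0]$. Its forces are $O(\lambda)$ by periodicity, so the proof of Lemma \ref{lem:shadow} gives a realization. In every realization, each initial pair has the unperturbed center of mass and momentum at time $-20$. By Lemma \ref{lem:CL}(iv), $\tilde M(-20)$ is therefore always within $N^{-c}$ of the unperturbed value in $\|\cdot\|_*$. Lemma \ref{lem:field} and a continuity argument start the following induction.

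\step{Induction.} Suppose that the $n$-th realization is ready at time $20n$ and that $\|\tilde M^n(20n)\|_*\leq\frac34\beta$. Let $n_0$ be a large multiple of $\log N$. By Lemmas \ref{lem:field} and \ref{lem:CL}(i) and continuity, $\|\tilde M^n\|_*\leq Cn_0^3$ during the last $n_0+1$ stages. In particular, Proposition \ref{prop:stage} applies with $M_-=\tilde M^n(20n-20)$.

Lemma \ref{lem:shadow} gives the next realization. By Lemma \ref{lem:field}(i), $\ef_n\leq N^{-c}$ with $c$ independent of $n$. The changes are summable over the stages, so all total displacements remain $O(N^{-c})$. Thus the new realization is ready at time $20n+20$.

We must compare $\tilde M^{n+1}$ with $\tilde M^n$. If $n\leq n_0$, they are $N^{-c}$ apart at time $-20$. Otherwise, choose a time in stage $n-n_0$ at distance at least $N^{-2}$ from the $O(N)$ nearby vertex times. Near this time, the accelerations and the inverse distances of colliding pairs are bounded by a fixed power of $N$. The two sets of paths differ there by at most $C2^{-20n_0}$. By interpolation, their velocities are also close. For $n_0$ large enough, $\tilde M^{n+1}-\tilde M^n$ is therefore $O(N^{-10})$ in $C^6$ at this time. It has mean zero, so its norm is at most $N^{-c}$ by Lemma \ref{lem:CL}(iv).

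Up to time $20n-20$, the two diagrams differ by $N^{-c}$. Lemma \ref{lem:field}, again with a continuity argument, gives $\|\tilde M^{n+1}(20n-20)-M_-\|_*\leq N^{-c}$. Proposition \ref{prop:stage}(iii) then gives
\[
\|\tilde M^{n+1}(20n+20)\|_*\leq\tfrac12\beta+N^{-c}\leq\tfrac34\beta.
\]

\step{Conclusion.} As $n\to\infty$, the realizations converge on bounded time intervals, and every vertex is eventually closed. By separation, after time $2$ two particles come within $r_2^2$ of each other only at a common vertex. So the limit solves \eqref{eq:micro}.

The comparison above also applies to the limit, and gives $\|\tilde M\|_*\leq\log^4N$ at all times. Testing against $\varphi(x/L)$ proves (c). Proposition \ref{prop:stage}(ii) and Lemma \ref{lem:two}(i) prove (b). Finally,
\[
U_N=L^{-d}\int\Big(h+\frac{|\nabla\phi|^2}{2\kappa}\Big)-\frac\lambda2\,\chi*\chi*G(0).
\]
Since $\chi*\chi*G(0)=O(\log L)$, (a) follows from \eqref{eq:short} and Lemma \ref{lem:field}(i).
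\end{proof}

\section{Proof of main results}\label{sec:MR}
We return to macroscopic units.

\subsection{Limits are measure-valued solutions}
We use \cite[Remark 3.5, Propositions 3.8 and 3.9]{Ros}, with uniform background and smearing length comparable to $N^{-1/d}$. Put $\mathfrak r_N=C\vep^{-2}N^{-2/d}\log N$, which tends to zero by \eqref{eq:range}. These results state that
\begin{gather}
U_N\geq-\mathfrak r_N,\qquad\Big|\int\varphi\,d(\rho_N-1)\Big|\leq C\vep\|\nabla\varphi\|_{L^\infty}(|U_N|+\mathfrak r_N)^{1/2},\label{eq:coer}\\
\frac1{\vep^2}\Big|\iint_{x\neq y}(\varphi(x)-\varphi(y))\cdot\nabla\g(x-y)\,d(\rho_N-1)^{\otimes2}\Big|\leq C\|\nabla\varphi\|_{L^\infty}(|U_N|+\mathfrak r_N).\label{eq:comm}
\end{gather}

\begin{proof}[Proof of Theorem \ref{thm:main}, \textup{(i)$\Rightarrow$(ii)}]
By \eqref{eq:coer}, the kinetic energy and $|U_N|$ are uniformly bounded, and $\rho_N\rightharpoonup1$. So $f=f_{t,x}\,dx\,dt$ and $j_N\rightharpoonup u$. The continuity equation gives $\dv u=0$. Along a subsequence, the second velocity moments converge to $\int v\otimes v\,df_{t,x}+R_t$, and $R_t\geq0$ by lower semicontinuity. The energy identity follows from $U_N\to0$ in $L^1$.

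For a divergence-free field $\varphi$, the terms in \eqref{eq:comm} that involve the background vanish. Hence
\[
\Big|\frac d{dt}\int\varphi\cdot dj_N-\int\nabla\varphi:v\otimes v\,df_N\Big|\leq C\|\nabla\varphi\|_{L^\infty}(|U_N|+\mathfrak r_N).
\]
Letting $N\to\infty$ gives the momentum equation.
\end{proof}

\subsection{Measure-valued solutions are limits}
We first show how to build a density from its moments. A vector $(M,J)$ of moments and fluxes determines the matrix $\mathbf M$ of the integrals of $(1,v)\otimes(1,v)$.

\begin{lemma}\label{lem:mom}
On any compact set of vectors $(M,J)$ with $\mathbf M>0$, and for all large $V$, there is a smooth choice of a density in $C_c^\infty(B_{0.95V})$ that has these moments and fluxes and is positive on the core.
\end{lemma}
\begin{proof}
A nonnegative polynomial in the span of $1$, $v$, $v\otimes v$ and $|v|^2v$ has no cubic part. If it is nonzero, it therefore pairs positively with $(M,J)$. By the separation theorem, $(M,J)$ is interior to the convex cone generated by the nonnegative $C_c^\infty$ densities. This gives local affine choices, which we patch by a partition of unity on a neighborhood of the compact set. Finally, add a small multiple of a bump that is positive on the core, after subtracting its moments and fluxes from $(M,J)$.
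\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, \textup{(ii)$\Rightarrow$(i)}]
Extend $(f,R)$ to all times by weak limits of the Galerkin approximations of \eqref{eq:Eul}, starting from $u(0)$ and $u(T)$. Add a multiple of $I$ to $R$ to keep the energy equal to $E$. Mollify in $(t,x)$, and add $\alpha I$ to the stress. We obtain a family $f^1$ with barycenter $u^1$, and a smooth solution of
\[
\p_tu^1+\dv\Sigma+\nabla p=0,\qquad\Sigma\geq\int v\otimes v\,df^1+\alpha I,\qquad\int\tr\Sigma\,dx=2E+d\alpha.
\]

Let $\bar u$ be the mean of $u^1$, and let $\Sigma_0=\bar u\otimes\bar u+bI$ have trace $2E+d\alpha$. Then $b\geq\alpha$. Take a compactly supported cutoff $\zeta(t)$, equal to $1$ on $[-1,T+1]$, and replace $(u^1,\Sigma,p)$ by
\[
\big(\bar u+\zeta(u^1-\bar u),\ \ \zeta\Sigma+(1-\zeta)\Sigma_0-\dot\zeta\,\mathcal R(u^1-\bar u),\ \ \zeta p\big).
\]
The equation and the energy are preserved. By convexity, $\mathbf M>0$ everywhere if $\dot\zeta$ is small. Set $\bar e=\frac12\tr\Sigma$. Its integral is constant, so the last equation of \eqref{eq:prof} has a smooth solution $\bar q$, vanishing for large $|t|$.

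Let $f^2$ be a truncation and mollification of $f^1$ in $v$, and let $\zeta_1(t)$ be a cutoff supported in $[-1,T+1]$ and equal to $1$ on $[0,T]$. We have $\mathbf M-(1-\alpha)\zeta_1\mathbf M[f^1]\geq\alpha\mathbf M>0$. Positivity persists with $f^2$ in place of $f^1$, if the approximation is fine enough. By Lemma \ref{lem:mom}, we can add a density to $(1-\alpha)\zeta_1f^2$ so that the sum $\bar f$ has the required moments and fluxes. On $[0,T]$, the added mass is at most $2\alpha$.

After a translation in time, $(\bar f,p)$ is a profile. As $\alpha$ and the mollification scales tend to zero, $\bar f\rightharpoonup f$ on $[0,T]$ and its energy tends to $E$. Its barycenter tends weakly to $u$, uniformly in time. Proposition \ref{prop:main} and a diagonal argument complete the proof.
\end{proof}

\subsection{Monokinetic limits and high energies}
\begin{proof}[Proof of Corollary \ref{cor:main}]
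If \eqref{eq:cold} holds, then $E_N\to\frac12\|u(t)\|_{L^2}^2$ for every $t$. So this norm is constant, and Theorem \ref{thm:main} applies with $R=0$.

Conversely, apply the theorem to $f_{t,x}=\delta_{u(t,x)}$ and $E=\frac12\|u(0)\|_{L^2}^2$. For a smooth field $w$, we have, uniformly in $t$,
\[
\frac1{2N}\sum_i|v_i-w(x_i)|^2+U_N=E_N-\int w\cdot dj_N+\frac12\int|w|^2\,d\rho_N\to\frac12\|u(t)-w\|_{L^2}^2.
\]
Also $U_N\geq-\mathfrak r_N$ and $W_2(\rho_N,1)\to0$ uniformly. So the quantity in \eqref{eq:cold} at time $t$ is at most $2\|u(t)-w\|_{L^2}+\|u(t)-w\|_{L^2}^2+o(1)$. The set $u([0,T])$ is compact in $L^2$, so finitely many smooth fields $w$ approximate it to any accuracy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hot}]
Extend $u$ to a smooth divergence-free field with constant mean that equals its mean for large $|t|$. Let $W=N^a$. The fields
\[
W^{-1}u(t/W,x),\qquad\bar S=-W^{-2}(\mathcal R\p_tu)(t/W,x),\qquad\bar e=\tfrac d2,\qquad\bar q=0,\qquad p=0
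\]
satisfy \eqref{eq:prof}. By Lemma \ref{lem:mom}, for large $N$ and after a translation in time, they come from profiles with uniform bounds. Apply Proposition \ref{prop:main} with the exponent $\theta+2a$, and let $y_i$ be the trajectories. Then $x_i(t)=y_i(Wt)$ solves \eqref{eq:New} with the exponent $\theta$ and has energy $O(W^2)$. By (c), the errors in $\rho_N$ and $j_N$, tested against a smooth function, are $O(N^{a-1/d}\log^4N)$. This tends to zero.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bol} S. Bolotin, \emph{Degenerate billiards in celestial mechanics}, arXiv:1612.08907.
\bibitem{BM} S. Bolotin and R. MacKay, \emph{Periodic and chaotic trajectories of the second species for the $n$-centre problem}, Celestial Mech. Dynam. Astronom., 77 (2000).
\bibitem{BD} C. Bonatti and L. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math., 143 (1996).
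\bibitem{Bre84} Y. Brenier, \emph{Averaged multivalued solutions for scalar conservation laws}, SIAM J. Numer. Anal., 21 (1984).
\bibitem{Bre00} Y. Brenier, \emph{Convergence of the Vlasov-Poisson system to the incompressible Euler equations}, Comm. Partial Differential Equations, 25 (2000).
\bibitem{BG} Y. Brenier and E. Grenier, \emph{Limite singuli\`ere du syst\`eme de Vlasov-Poisson dans le r\'egime de quasi neutralit\'e: le cas ind\'ependant du temps}, C. R. Acad. Sci. Paris S\'er. I Math., 318 (1994).
\bibitem{CVWY} R. M. Chen, A. Vasseur, D. Wang, and C. Yu, \emph{Universality in the low Mach number limit via a convex integration framework}, arXiv:2601.19744.
\bibitem{DS10} C. De Lellis and L. Sz\'ekelyhidi, Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal., 195 (2010).
\bibitem{DS13} C. De Lellis and L. Sz\'ekelyhidi, Jr., \emph{Dissipative continuous Euler flows}, Invent. Math., 193 (2013).
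\bibitem{DM} R. DiPerna and A. Majda, \emph{Oscillations and concentrations in weak solutions of the incompressible fluid equations}, Comm. Math. Phys., 108 (1987).
\bibitem{DX} S. Dostoglou and J. Xue, \emph{Macroscopic non-uniqueness and limits of Hamiltonian dynamics}, arXiv:1508.07326.
\bibitem{HI} D. Han-Kwan and M. Iacobelli, \emph{From Newton's second law to Euler's equations of perfect fluids}, Proc. Amer. Math. Soc., 149 (2021).
\bibitem{Lio} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications. I}, J. Math. Kyoto Univ., 34 (1994).
\bibitem{Ros} M. Rosenzweig, \emph{On the rigorous derivation of the incompressible Euler equation from Newton's second law}, Lett. Math. Phys., 113 (2023). Numbering as in arXiv:2104.11723.
\bibitem{Ros26} M. Rosenzweig, \emph{Commutators, mean-field, and supercritical mean-field limits for Coulomb/Riesz gases}, arXiv:2603.02169.
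\bibitem{RS} M. Rosenzweig and S. Serfaty, \emph{The Lake equation as a supercritical mean-field limit}, arXiv:2408.14642.
\bibitem{Ser} S. Serfaty, \emph{Mean field limit for Coulomb-type flows}, with an appendix by M. Duerinckx and S. Serfaty, Duke Math. J., 169 (2020).
\bibitem{SW} L. Sz\'ekelyhidi, Jr. and E. Wiedemann, \emph{Young measures generated by ideal incompressible fluid flows}, Arch. Ration. Mech. Anal., 206 (2012).
\end{thebibliography}

\end{document}
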